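# Smooth valuations are dense in the space of all continuous valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Knoerr proved that smooth valuations are dense among the continuous valuations on convex functions that are invariant under adding affine functions. We remove the invariance hypothesis: every continuous valuation on finite convex functions is a limit of smooth ones. This follows from a regularity theorem, which identifies the smooth valuations with the compactly supported smooth vectors of a Heisenberg group. We deduce that a continuous valuation on convex bodies is given by a smooth form on the normal cycle if and only if it is smooth under the affine group. Consequently, polynomial valuations are dense in all continuous valuations on convex bodies. This answers a question of Alesker.

## 1. Introduction

### 1.1 Definitions

Let $\mathcal C$ be the space of convex functions $f:\mathbb R^n\to\mathbb R$ with the topology of locally uniform convergence. Let $\mathcal A\subset\mathcal C$ be the affine functions, and let $B_R$ be the closed ball of radius $R$ about $0$. A map $\mu:\mathcal C\to\mathbb R$ is a *valuation* if
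$$\mu(f\vee g)+\mu(f\wedge g)=\mu(f)+\mu(g)\qquad\text{whenever } f,\ g,\ f\wedge g\in\mathcal C .$$
It is *supported in* a compact set $S$ if $\mu(f)=\mu(g)$ whenever $f=g$ near $S$. It is *polynomial* if $\ell\mapsto\mu(f+\ell)$ is a polynomial on $\mathcal A$ whose degree is bounded independently of $f$. All spaces of valuations carry the topology of uniform convergence on compact sets.

Let $J^1=\mathbb R^n\times\mathbb R\times\mathbb R^n$, with coordinates $(x,z,y)$, and put $j^1f(x)=(x,f(x),\nabla f(x))$. We call a continuous valuation $\mu$ *smooth* if there is a smooth $n$-form $\tau$ on $J^1$, vanishing for large $|x|$, such that $\mu(f)=\int_{\mathbb R^n}(j^1f)^*\tau$ for all smooth $f\in\mathcal C$. Equivalently,
$$\mu(f)=\sum_{\kappa}\int_{\mathbb R^n} b_\kappa(x,f,\nabla f)\,M_\kappa(D^2f)\,dx\qquad(f\in\mathcal C\cap C^\infty).\tag{1}$$
Here the $b_\kappa\in C^\infty(J^1)$ vanish for large $|x|$. The $M_\kappa$ are minors forming a basis of the span of all minors of a symmetric matrix, including the empty minor $1$.

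Every such $\tau$ defines a continuous valuation (Proposition 2.2). If $\tau$ is pulled back from $T^*\mathbb R^n=\{(x,y)\}$, this valuation is $f\mapsto D(f)[\tau]$, where $D(f)$ is Fu's differential cycle [Fu]. These are the smooth valuations of Knoerr [K1]. They correspond to coefficients $b_\kappa$ that do not depend on $z$.

The Heisenberg group $H=\mathbb R^n\times\mathcal A$ acts on $\mathcal C$ by
$$p\cdot f=f(\cdot+a)+\ell,\qquad p=(a,\ell).$$
We say that a function $F(p,f)$ is *smooth in $p$* if it is $C^\infty$ in $p$ and all its $p$-derivatives, including $F$ itself, are jointly continuous. A valuation $\mu$ is *$H$-smooth* if $\mu(p\cdot f)$ is smooth in $p$.

Let $\mathcal K^d$ be the space of nonempty compact convex subsets of $\mathbb R^d$, $d\ge2$. A continuous valuation $\nu$ on $\mathcal K^d$ is called:

- *polynomial* if $v\mapsto\nu(K+v)$ is a polynomial of degree bounded independently of $K$;
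- *affine-smooth* if $\nu(gK)$ is smooth in $g\in\mathrm{Aff}(d)$, in the sense above;
- *smooth* if $\nu(K)=\mathrm{nc}(K)[\omega]$ for a smooth $(d-1)$-form $\omega$ on $\mathbb R^d\times S^{d-1}$, where $\mathrm{nc}(K)$ is the normal cycle.

The customary extra term $\int_K\varphi$ in the last definition can be absorbed into $\omega$ by Stokes' theorem.

### 1.2 Previous results

*Convex functions.* Let $\mathrm{VConv}_k$ be the space of continuous $k$-homogeneous valuations with $\mu(f+\ell)=\mu(f)$ for all $\ell\in\mathcal A$. The main theorem of [K1] says that the smooth elements of $\mathrm{VConv}_k$ are sequentially dense in it. Knoerr later proved that an element of $\mathrm{VConv}_k$ is smooth if and only if it is a smooth vector for translations [K3, Theorem D]. He then obtained analogous representation and density theorems for measure-valued *polynomial* local functionals [K4], [K5, Theorem B]. All these results assume invariance or polynomiality, which is what provides a homogeneous decomposition.

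*Convex bodies.* Alesker proved the density of smooth valuations among translation invariant and among polynomial valuations [A2, A4, A5]. Hofstätter and Knoerr [HK] gave a new proof in the translation invariant case. Without invariance, Alesker [A5, Theorem 5.2.2] represented by forms the affine-smooth vectors of the space of *quasi-smooth* valuations. Quasi-smoothness assumes that $\nu(tK+v)$ is $C^d$ in $(t,v)$ up to and including $t=0$, continuously in $K$.

The density of polynomial valuations in *all* continuous valuations was announced in Alesker's ICM lecture [A3]. In [A4, Remark 0.4] he reported a gap in the argument and wrote: "So we do not know if this fact is true." To my knowledge, the question has remained open.

### 1.3 New results

**Theorem A.** *Let $\mu$ be any continuous valuation on $\mathcal C$.*

1. *There is a sequence of smooth valuations $\mu_j$ converging to $\mu$ uniformly on compact subsets of $\mathcal C$.*
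2. *The $\mu_j$ can be taken of the form $D(\cdot)[\tau_j]$ if and only if $\mu(f+c)=\mu(f)$ for all $f\in\mathcal C$ and $c\in\mathbb R$.*
3. *$\mu$ lies in the closure of the smooth polynomial valuations.*

Part 2 determines exactly the closure of the class of valuations constructed in [K1].

**Theorem B.** *A compactly supported continuous valuation on $\mathcal C$ is smooth if and only if it is $H$-smooth. If such a valuation is also invariant under adding constants, then it has the form $D(\cdot)[\tau]$.*

**Theorem C.** *A continuous valuation on $\mathcal K^d$ is smooth if and only if it is affine-smooth.*

Thus quasi-smoothness can be dropped from Alesker's definition of a smooth valuation.

**Corollary D.** *Every continuous valuation on $\mathcal K^d$ is the limit of a sequence of smooth polynomial valuations. If it is invariant under a closed subgroup of $O(d)$, the approximating valuations can be chosen invariant too.*

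In particular, the rotation invariant polynomial valuations classified in [A1] are dense in all continuous rotation invariant valuations.

### 1.4 Method and credits

The key step is Lemma 3.1. It shows that a valuation which is differentiable in affine directions is automatically differentiable in the direction of every hinge function $\max(\ell,0)$, and that the derivative is again a continuous valuation. Smooth functions are superpositions of hinges. We therefore obtain a differential calculus that replaces the homogeneous decomposition. The Riemann–Lebesgue lemma then forces the first variation to be a Monge–Ampère operator.

Several ingredients come from elsewhere.

- The Fourier representation by hinges goes back to Barron and Breiman [Ba, Br].
- Our derivatives play the role of the Goodey–Weil distributions [GW, K2].
- The passage from oscillations to minors follows the theory of null Lagrangians [BCO].
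- Section 2 uses Minty's parametrization, as in [AA].
- Lipschitz regularization was used for valuations in [CLM].
- The strategy of localizing a valuation on bodies to hemispheres, and then passing to functions, is that of [HK] and [K1].

We do not use Alesker's irreducibility theorem.

## 2. Valuations defined by forms

**Lemma 2.1.** *Let $F$, $G$ and $F\wedge G$ be continuous convex functions on a closed convex set, and suppose that $F$ and $G$ attain their minima. Then $\min(F\vee G)=\max(\min F,\min G)$.*

*Proof.* Let $c$ be the right side. Clearly $F\vee G\ge c$. The nonempty closed sets $\{F\le c\}$ and $\{G\le c\}$ have a convex, hence connected, union. So they intersect. ∎

For $f\in\mathcal C$ and $w\in\mathbb R^n$, let $x_f(w)$ be the minimizer of $f+\frac12|\cdot-w|^2$. It is standard that $x_f$ is $1$-Lipschitz, that $w-x_f(w)\in\partial f(x_f(w))$, and that $x_f(w)$ is continuous in $f$. Put
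$$\gamma_f(w)=\big(x_f(w),\,f(x_f(w)),\,w-x_f(w)\big)\in J^1,\qquad \Gamma(f)[\tau]=\int_{\mathbb R^n}\gamma_f^*\tau .$$

**Proposition 2.2.** *Let $\tau$ be a smooth $n$-form on $J^1$ vanishing for $|x|>R$. Then $\Gamma(\cdot)[\tau]$ is a continuous, $H$-smooth valuation supported in $B_R$. It equals $\int(j^1f)^*\tau$ for smooth $f$. For each compact $\mathcal F\subset\mathcal C$ there are a constant $C$ and a compact set $Y\subset J^1$, depending only on $\mathcal F$ and $R$, such that*
$$|\Gamma(f)[\tau]|\le C\sup_Y|\tau|\qquad(f\in\mathcal F).\tag{2}$$

*Proof.* The functions in $\mathcal F$ are uniformly bounded and uniformly Lipschitz on bounded sets. Hence so are the maps $\gamma_f$. If $|x_f(w)|\le R$, then $w\in B_R+\partial f(B_R)$. So the forms $\gamma_f^*\tau$ vanish outside a fixed ball, and (2) follows. The part of $\gamma_f$ lying over $B_R$ depends only on $f$ near $B_R$, which gives the statement on the support.

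If $f_j\to f$, then $\gamma_{f_j}\to\gamma_f$ locally uniformly, with locally bounded Lipschitz constants. The Jacobian minors therefore converge weak* in $L^\infty$ on every ball [Da, Theorem 8.20]. This proves continuity. For smooth $f$, the map $x_f$ is an orientation preserving diffeomorphism and $\gamma_f=j^1f\circ x_f$, which gives the stated formula.

Suppose that $f\wedge g$ is convex. Put $F=f+\frac12|\cdot-w|^2$ and $G=g+\frac12|\cdot-w|^2$. On the set of $w$ where $\min F\le\min G$ we have $\gamma_{f\wedge g}=\gamma_f$ and, by Lemma 2.1, $\gamma_{f\vee g}=\gamma_g$. Elsewhere the roles of $f$ and $g$ are exchanged. Locally Lipschitz maps that agree on a measurable set have the same derivative almost everywhere on it. This proves the valuation property.

Finally, for $p=(a,\ell)$ put $\Psi_p(x,z,y)=(x-a,\,z+\ell(x-a),\,y+\nabla\ell)$. Then
$$\Gamma(p\cdot f)[\tau]=\Gamma(f)[\Psi_p^*\tau].\tag{3}$$
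This holds for smooth $f$ by a change of variables, and in general by continuity. Together with (2), it gives $H$-smoothness. ∎

For forms on $T^*\mathbb R^n$ we have $\Gamma(f)[\tau]=D(f)[\tau]$. Indeed, the two sides agree for smooth $f$, and $D(\cdot)[\tau]$ is continuous [K1, §4.1].

## 3. Differentiating a valuation

Fix $R>0$ and put $r=R+1$. Let $\mathcal V$ be the space of continuous valuations $\mu$ supported in $B_R$ for which $\mu(f+\ell)$ is smooth in $\ell\in\mathcal A$. The operators
$$\partial_\ell\mu(f)=\tfrac{d}{dt}\big|_0\,\mu(f+t\ell)\quad(\ell\in\mathcal A),\qquad U_g\mu(f)=\mu(f+g)\quad(g\in\mathcal C)$$
preserve $\mathcal V$ and commute with each other. Write $\ell_\pm=\max(\pm\ell,0)$ and define
$$\Lambda_\ell\mu(f)=\int_0^1(\partial_\ell\mu)(f+t\ell_-)\,dt+\mu(f+\ell_-)-\mu(f).$$
The operators $\Lambda_\ell$ are built from $\partial_\ell$ and $U_g$, so they also preserve $\mathcal V$ and commute. Iterating the definition shows that
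$$(\ell_1,\dots,\ell_k,f)\mapsto\Lambda_{\ell_1}\cdots\Lambda_{\ell_k}\mu(f)\quad\text{is continuous on }\mathcal A^k\times\mathcal C.\tag{4}$$

**Lemma 3.1.** *For $\mu\in\mathcal V$, $f\in\mathcal C$ and $\ell\in\mathcal A$,*
$$\lim_{s\downarrow0}\frac{\mu(f+s\ell_+)-\mu(f)}{s}=\Lambda_\ell\mu(f).$$

*Proof.* For $s,t\ge0$ put $u(s)=\mu(f+s\ell_+)-\mu(f)$ and $v(t)=\mu(f+t\ell_-)$. The functions $f+s\ell_+$ and $f+t\ell_-$ have minimum $f$ and maximum
$$f+s\ell_++t\ell_-=f+(t+s)\ell_-+s\ell .$$
By the valuation property,
$$u(s)+v(t)=\mu\big(f+(t+s)\ell_-+s\ell\big)=v(t+s)+\int_0^s(\partial_\ell\mu)\big(f+(t+s)\ell_-+s'\ell\big)\,ds'.$$
Integrating over $t\in[0,1]$ gives
$$u(s)=\int_1^{1+s}v(t)\,dt-\int_0^sv(t)\,dt+\int_0^1\!\!\int_0^s(\partial_\ell\mu)\big(f+(t+s)\ell_-+s'\ell\big)\,ds'\,dt .$$
All integrands are continuous. Divide by $s$ and let $s\downarrow0$. ∎

Let $Z\subset\mathcal A$ be the compact set consisting of the constant $1$ and the functions $\theta\cdot x-b$ with $|\theta|=1$ and $|b|\le r$. For a finite signed measure $\sigma$ on $Z$ put
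$$g_\sigma=\int_Z\ell_+\,d\sigma(\ell),\qquad\Lambda_\sigma=\int_Z\Lambda_\ell\,d\sigma(\ell).$$
By (4), applied to $\mu$ and to its derivatives in affine directions, the $\Lambda_\sigma$ are commuting operators on $\mathcal V$.

**Lemma 3.2.** *Let $\mu\in\mathcal V$, let $f_0,f_1\in\mathcal C$, and put $f_t=(1-t)f_0+tf_1$. If $f_1-f_0=g_\sigma$ on $B_r$, then*
$$\mu(f_1)-\mu(f_0)=\int_0^1\Lambda_\sigma\mu(f_t)\,dt .$$

*Proof.* First suppose that $\sigma\ge0$ and that $f_1=f_0+g_\sigma$ everywhere. By Lemma 3.1 and (4), the continuous function $(s_1,\dots,s_k)\mapsto\mu(f_0+\sum s_i(\ell_i)_+)$ has continuous right partial derivatives on $[0,\infty)^k$. It is therefore $C^1$, and the chain rule proves the claim for finitely supported $\sigma$. Any $\sigma\ge0$ is a weak limit of finitely supported measures $\sigma_j\ge0$. Then $g_{\sigma_j}\to g_\sigma$ in $\mathcal C$, so $\Lambda_\ell\mu(f_0+tg_{\sigma_j})$ converges uniformly in $(t,\ell)\in[0,1]\times Z$. Hence the formula passes to the limit.

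In general, write $\sigma=\sigma^+-\sigma^-$ with $\sigma^\pm\ge0$. For $0\le t<t+s\le1$, the convex functions $f_{t+s}+sg_{\sigma^-}$ and $f_t+sg_{\sigma^+}$ agree on $B_r$. So $\mu$ takes the same value on them. By the first case,
$$\begin{aligned}\mu(f_{t+s})-\mu(f_t)&=\big[\mu(f_t+sg_{\sigma^+})-\mu(f_t)\big]-\big[\mu(f_{t+s}+sg_{\sigma^-})-\mu(f_{t+s})\big]\\&=s\,\Lambda_\sigma\mu(f_t)+o(s).\end{aligned}$$
Thus the continuous function $t\mapsto\mu(f_t)$ has the continuous right derivative $\Lambda_\sigma\mu(f_t)$. ∎

Taking $f_0=f_1$ shows that $\Lambda_\sigma$ depends only on the restriction of $g_\sigma$ to $B_r$. We extend $g_\sigma$ and $\Lambda_\sigma$ linearly to complex measures. If $\varphi=g_\sigma$ on $B_r$, we put
$$\delta_\varphi=\Lambda_\sigma,\qquad\|\varphi\|_*=\inf\{|\sigma'|(Z):\ g_{\sigma'}=\varphi\text{ on }B_r\}.$$

Every smooth function has such a representation. Let $e_\xi(x)=e^{i\xi\cdot x}$. For $|\theta|=1$ and $x\in B_r$, Taylor's formula gives
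$$e_{\lambda\theta}(x)=e^{-i\lambda r}+i\lambda e^{-i\lambda r}(\theta\cdot x+r)_+-\lambda^2\int_{-r}^re^{i\lambda b}(\theta\cdot x-b)_+\,db.\tag{5}$$
Hence $\|e_\xi\|_*\le C(1+|\xi|)^2$. Now multiply by a cutoff equal to $1$ on $B_r$ and apply Fourier inversion. For $\varphi,\chi\in C^\infty(\mathbb R^n)$ this yields
$$\|\varphi\|_*\le C\|\varphi\|_{C^{n+3}(B_{r+1})},\qquad\|\chi e_\xi\|_*\le C_\chi(1+|\xi|)^2.\tag{6}$$

We thus have commuting operators $\delta_\varphi$ on $\mathcal V$ (complexified when $\varphi$ is complex). They depend linearly on $\varphi|_{B_r}$ and satisfy
$$|\delta_{\varphi_1}\cdots\delta_{\varphi_k}\mu(f)|\le\max_{Z^k}|\Lambda_{\ell_1}\cdots\Lambda_{\ell_k}\mu(f)|\;\prod_i\|\varphi_i\|_*.\tag{7}$$
The same bound holds for the difference of the values at two convex functions. By (4) and (6), $\delta_{\varphi_1}\cdots\delta_{\varphi_k}\mu(f)$ is therefore jointly continuous on $(C^\infty)^k\times\mathcal C$. Lemma 3.2 becomes
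$$\mu(f+\varphi)-\mu(f)=\int_0^1\delta_\varphi\mu(f+t\varphi)\,dt\qquad(f,\,f+\varphi\in\mathcal C,\ \ \varphi\in C^\infty).\tag{8}$$

Call $f$ *strongly convex* if $f-\varepsilon|x|^2$ is convex for some $\varepsilon>0$. For such $f$ and real $\varphi_i\in C_c^\infty$, the function $t\mapsto\mu(f+\sum t_i\varphi_i)$ is defined near $t=0$. By (8) it is smooth, and differentiation in $t_i$ corresponds to applying $\delta_{\varphi_i}$ to $\mu$.

**Lemma 3.3.** *Let $\mu\in\mathcal V$ and $f\in\mathcal C$.*

*(a) If $\varphi,\psi\in C^\infty$ have disjoint supports, then $\delta_\varphi\delta_\psi\mu(f)=0$.*

*(b) For $\chi\in C^\infty$ and $|\theta|=1$, we have $\delta_{\chi e_{-\lambda\theta}}\delta_{e_{\lambda\theta}}\mu(f)=o(\lambda^4)$ as $\lambda\to\infty$.*

*Proof.* (a) By continuity we may assume that $f$ is strongly convex. We may also assume that $\varphi,\psi$ are real and compactly supported. Each is a difference of nonnegative test functions supported in a small neighbourhood of its support, so we may take $\varphi,\psi\ge0$. For small $s,t\ge0$, the valuation property gives
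$$\mu(f+s\varphi+t\psi)+\mu(f)=\mu(f+s\varphi)+\mu(f+t\psi).$$
Apply $\partial_s\partial_t$ at $0$.

(b) Put $k_\ell(b)=\Lambda_\ell\Lambda_{\theta\cdot x-b}\,\mu(f)$. By (5), uniformly in $\ell\in Z$,
$$\Lambda_\ell\delta_{e_{\lambda\theta}}\mu(f)=O(\lambda)-\lambda^2\int_{-r}^re^{i\lambda b}k_\ell(b)\,db .$$
By (4), the family $\{k_\ell:\ell\in Z\}$ is compact in $C[-r,r]$. The Riemann–Lebesgue lemma holds uniformly on compact families, so this expression is $o(\lambda^2)$ uniformly in $\ell$. Since $\|\chi e_{-\lambda\theta}\|_*=O(\lambda^2)$, the claim follows. ∎

## 4. Proof of Theorem B

We need an algebraic fact that is classical in the theory of null Lagrangians. We include a proof.

**Lemma 4.1.** *Let $P$ be a smooth function on the cone $\mathrm{Sym}_+$ of positive definite $n\times n$ matrices. Suppose that $D^2P(A)[\xi\xi^T,\xi\xi^T]=0$ for all $A\in\mathrm{Sym}_+$ and $\xi\in\mathbb R^n$. Then $P$ is a linear combination of minors.*

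*Proof.* Differentiating the hypothesis in $\xi$ gives $D^2P[\xi\xi^T,\xi\eta^T+\eta\xi^T]=0$. Hence $D^2P[\xi\xi^T,\eta\eta^T]$ does not change when $\eta$ is replaced by $\eta+t\xi$. Differentiating further in $A$, we see that the polynomial
$$F_{k,A}(\xi_1,\dots,\xi_k)=D^kP(A)[\xi_1\xi_1^T,\dots,\xi_k\xi_k^T]$$
is invariant under all substitutions $\xi_i\mapsto\xi_i+t\xi_j$ with $i\ne j$. These substitutions generate $SL_k(\mathbb R)$.

If $k>n$, they can be used to make one argument zero, so $F_{k,A}=0$. Since the matrices $\xi\xi^T$ span the symmetric matrices, $P$ is a polynomial of degree at most $n$. The invariance therefore also holds at $A=0$.

Let $1\le k\le n$. By the first fundamental theorem of invariant theory [We], every $SL_k$-invariant polynomial in the $n\times k$ matrix $(\xi_1,\dots,\xi_k)$ is a polynomial in its $k\times k$ minors $\Delta_I$. Comparing degrees gives $F_{k,0}=\sum c_{IJ}\Delta_I\Delta_J$. On the other hand,
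$$\det\Big(\sum_it_i\xi_i\xi_i^T\Big)_{IJ}=t_1\cdots t_k\,\Delta_I\Delta_J .$$
So the degree $k$ part of $P$ has the same $k$-th derivative as $\sum c_{IJ}\det A_{IJ}$, and the two are equal. ∎

Smooth valuations are $H$-smooth by Proposition 2.2. For the converse, let $\mathcal S\subset\mathcal V$ be the space of $H$-smooth valuations supported in $B_R$, and let $\mu\in\mathcal S$. Put
$$X_i\mu(f)=\tfrac{\partial}{\partial a_i}\big|_{a=0}\,\mu(f(\cdot+a)).$$
This is a valuation supported in $B_R$. Moreover, $X_i\mu(p\cdot f)$ is the derivative of $\mu(p\cdot f)$ along a fixed smooth vector field on $H$. Hence $X_i\mu\in\mathcal S$.

### Step 1. The variations are smooth functions

For smooth $f\in\mathcal C$ and $\psi=(\psi_1,\dots,\psi_k)\in(C^\infty)^k$, $k\ge0$, define a distribution supported in $B_r$ by
$$\langle T_\mu(f;\psi),\varphi\rangle=\delta_\varphi\delta_{\psi_1}\cdots\delta_{\psi_k}\mu(f).$$
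Apply (8) with $\varphi=f(\cdot+a)-f$. The difference quotients of $f$ converge in $C^\infty$, so
$$X_i\mu(f)=\delta_{\partial_if}\,\mu(f).$$
Replace $f$ by $f+t_0\varphi+\sum t_j\psi_j$ in this identity, and apply $\partial_{t_0}\cdots\partial_{t_k}$ at $0$. The result is
$$\partial_iT_\mu(f;\psi)=-T_{X_i\mu}(f;\psi)+T_\mu(f;\psi,\partial_if)+\sum_{j=1}^kT_\mu(f;\psi_1,\dots,\partial_i\psi_j,\dots,\psi_k).\tag{9}$$
This computation is valid when $f$ is strongly convex and $\varphi,\psi_j$ are real test functions. The general case follows by linearity, by cutting off outside a neighbourhood of $B_r$, and by letting $\varepsilon\to0$ in $f+\varepsilon|x|^2$.

By (6) and (7), each of these distributions satisfies $|\widehat T(\xi)|\le C(1+|\xi|)^2$. The constant is uniform when $(f,\psi)$ ranges over a set that is compact in the $C^\infty$ topology. The exponent does not depend on $k$ or $\mu$.

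By (9) and induction, $\partial^\alpha T_\mu(f;\psi)$ is a finite linear combination of distributions $T_{\mu'}(f;\psi')$. Here $\mu'\in\mathcal S$, and the entries of $\psi'$ are derivatives of $f$ and of the $\psi_j$. Thus
$$|\xi^\alpha\,\widehat{T_\mu(f;\psi)}(\xi)|\le C_\alpha(1+|\xi|)^2$$
for every $\alpha$, with the same uniformity. By Fourier inversion, $T_\mu(f;\psi)$ is a smooth function. By dominated convergence, it depends continuously on $(f,\psi)$, all in the $C^\infty$ topology. Formula (8) now holds pointwise:
$$T_\mu(f+\varphi;\psi)-T_\mu(f;\psi)=\int_0^1T_\mu(f+t\varphi;\psi,\varphi)\,dt\qquad(f,\,f+\varphi\in\mathcal C\cap C^\infty).\tag{10}$$

We write $E(f)=T_\mu(f)$ for the case $k=0$, and $L_f\psi=T_\mu(f;\psi)$ for the case $k=1$.

### Step 2. $L_f$ is a differential operator of order at most two

The map $L_f:C^\infty(\mathbb R^n)\to C(B_r)$ is linear and continuous, so it is bounded by some $C^m$ seminorm. By Lemma 3.3(a), the distribution $\psi\mapsto L_f\psi(x)$ is supported in $\{x\}$. Therefore
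$$L_f=\sum_{|\alpha|\le m}c_\alpha(x)\partial^\alpha .$$
Applying $L_f$ to monomials shows inductively that the $c_\alpha$ are smooth and supported in $B_r$.

By Lemma 3.3(b), for every test function $\chi$ and every unit vector $\theta$,
$$\sum_\alpha(i\lambda\theta)^\alpha\int\chi\,c_\alpha\,dx=\int\chi e_{-\lambda\theta}\,L_fe_{\lambda\theta}\,dx=o(\lambda^4).$$
The left side is a polynomial in $\lambda$. Hence $c_\alpha=0$ for $|\alpha|\ge4$.

Since the operators $\delta_\varphi$ commute, $L_f$ equals its formal transpose. The third-order coefficients of the transpose are $-c_\alpha$. Hence $c_\alpha=0$ for $|\alpha|=3$ as well.

### Step 3. $E$ is a Monge–Ampère operator

By (10) and Step 2, $E(f)(x)$ depends only on $x$ and on $j^2f(x)=(f(x),\nabla f(x),D^2f(x))$.

Let $\mathcal Q$ be the set of quadratic polynomials with positive definite Hessian. By Step 1 and (10), the function $(q,x)\mapsto E(q)(x)$ is smooth on $\mathcal Q\times\mathbb R^n$. The map $(q,x)\mapsto(x,j^2q(x))$ is a diffeomorphism onto $J^1\times\mathrm{Sym}_+$. So there is a smooth function $P(x,z,y,A)$ on $J^1\times\mathrm{Sym}_+$, vanishing for $|x|>r$, such that
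$$E(f)(x)=P(x,j^2f(x))\qquad\text{for all smooth }f\text{ with }D^2f>0 .$$

Let $q\in\mathcal Q$, and let $\psi_1,\psi_2$ be real smooth functions with bounded Hessians. Differentiating $E(q+s\psi_1+t\psi_2)$ gives
$$T_\mu(q;\psi_1,\psi_2)=D^2P(x,j^2q)[j^2\psi_1,j^2\psi_2],$$
where $D^2P$ is taken in the variables $(z,y,A)$. By bilinearity, this also holds for $\psi_1=e_{\lambda\theta}$ and $\psi_2=e_{-\lambda\theta}$. We have
$$j^2e_{\pm\lambda\theta}=e_{\pm\lambda\theta}\,(1,\ \pm i\lambda\theta,\ -\lambda^2\theta\theta^T).$$
So for every test function $\varphi$,
$$\delta_{e_{-\lambda\theta}}\delta_{e_{\lambda\theta}}(\delta_\varphi\mu)(q)=\lambda^4\int\varphi\;D_A^2P(x,j^2q)[\theta\theta^T,\theta\theta^T]\,dx+O(\lambda^3).$$
The left side is $o(\lambda^4)$ by Lemma 3.3(b), applied to $\delta_\varphi\mu\in\mathcal V$ with $\chi=1$. Since $\varphi$ and $q$ are arbitrary, $D_A^2P[\theta\theta^T,\theta\theta^T]$ vanishes identically. Lemma 4.1 gives
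$$P(x,z,y,A)=\sum_\kappa P_\kappa(x,z,y)\,M_\kappa(A).$$
Each $P_\kappa$ is a fixed linear combination of the values of $P$ at finitely many fixed matrices $A\in\mathrm{Sym}_+$. So $P_\kappa$ is smooth on $J^1$ and vanishes for $|x|>r$.

### Step 4. Integration

Let $f$ be smooth with $D^2f>0$. By (8),
$$\mu(f)-\mu(0)=\int_0^1\!\!\int f\,E(tf)\,dx\,dt=\sum_\kappa\int b_\kappa(x,f,\nabla f)\,M_\kappa(D^2f)\,dx,$$
where
$$b_\kappa(x,z,y)=z\int_0^1t^{\deg M_\kappa}P_\kappa(x,tz,ty)\,dt .$$
These coefficients are smooth and vanish for $|x|>r$. The constant $\mu(0)$ can be written as the integral of a test function of $x$. Thus $\mu$ agrees with some $\Gamma(\cdot)[\tau]$ on a dense subset of $\mathcal C$, and hence everywhere. So $\mu$ is smooth.

### Step 5. Valuations invariant under constants

Suppose now that $\mu(f+c)=\mu(f)$ for all constants $c$. Then $\delta_1\mu=0$, so $L_f1=0$ and $\int E(0)\,dx=0$. By (10), $P$ does not depend on $z$. Having integral zero, $E(0)$ equals $\operatorname{div}V$ for a compactly supported smooth vector field $V$.

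Define $P^{ij}=P^{ji}$ by $D_AP[S]=\sum P^{ij}S_{ij}$. Derivatives of minors are linear combinations of minors. So each $P^{ij}$ is a linear combination of minors of $A$, with coefficients that are smooth in $(x,y)$ and vanish for $|x|>r$.

If $D^2f>0$, then $L_f$ is the linearization of $E$ at $f$, so its second-order coefficients are $P^{ij}(x,\nabla f,D^2f)$. The operator $L_f-\sum\partial_i(P^{ij}\partial_j\,\cdot\,)$ is therefore symmetric and of order at most one. It thus has order zero. It also annihilates $1$, so it vanishes. Taylor's formula now gives
$$\begin{aligned}\mu(f)&=\mu(0)+\int fE(0)\,dx+\int_0^1(1-t)\int f\,L_{tf}f\,dx\,dt\\&=\mu(0)-\int V\cdot\nabla f\,dx-\int_0^1(1-t)\int\sum_{i,j}P^{ij}(x,t\nabla f,tD^2f)\,\partial_if\,\partial_jf\,dx\,dt .\end{aligned}$$
This has the form (1) with coefficients independent of $z$. By density, $\mu=D(\cdot)[\tau]$ for a form $\tau$ on $T^*\mathbb R^n$. Theorem B is proved. ∎

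**Remark.** Neither half of $H$ can be omitted. The valuation $f\mapsto f(0)$ is smooth under $\mathcal A$. For a nonzero test function $\rho\ge0$, the valuation $f\mapsto\int\rho\,|f|\,dx$ is smooth under translations. Neither is $H$-smooth, so neither is smooth.

## 5. Proof of Theorem A

A continuous valuation need not have compact support, so we first truncate. For $j\in\mathbb N$ define $\Theta_j:\mathcal C\to\mathcal C$ by
$$\Theta_jf(x)=\min_{|w|\le j}\big(f(w)+j|x-w|\big).$$
This map has the following properties.

- We have $\sup|\Theta_jf-\Theta_jg|\le\sup_{B_j}|f-g|$ and $\Theta_j(f+c)=\Theta_jf+c$.
- If $f\wedge g$ is convex, then $\Theta_j(f\wedge g)=\Theta_jf\wedge\Theta_jg$. By Lemma 2.1, also $\Theta_j(f\vee g)=\Theta_jf\vee\Theta_jg$.
- We have $\Theta_jf(x)=f(x)$ if $|x|\le j$ and $f$ has a subgradient of norm at most $j$ at $x$.

In particular, $\mu\circ\Theta_j$ is a continuous valuation supported in $B_j$.

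Lebesgue measure $dp$ is a bi-invariant Haar measure on $H$. Choose $0\le\rho_j\in C_c^\infty(H)$ with integral $1$ and with supports shrinking to the identity. Put
$$\mu_j(f)=\int_H\rho_j(p)\,\mu\big(\Theta_j(p\cdot f)\big)\,dp .$$
This is a compactly supported continuous valuation. It is $H$-smooth, because
$$\mu_j(p'\cdot f)=\int_H\rho_j(p\,p'^{-1})\,\mu\big(\Theta_j(p\cdot f)\big)\,dp .$$
By Theorem B, $\mu_j$ is smooth.

Suppose that $\mu_j$ does not converge to $\mu$ uniformly on some compact set. Then, along a subsequence, there are $\varepsilon>0$, functions $f_j\to f$ and points $p_j\in\operatorname{supp}\rho_j$ with
$$|\mu(\Theta_j(p_j\cdot f_j))-\mu(f_j)|\ge\varepsilon .$$
Since $p_j\cdot f_j\to f$, these functions have uniformly bounded subgradients on each ball. For large $j$, the map $\Theta_j$ does not change them on that ball. Hence $\Theta_j(p_j\cdot f_j)\to f$, which contradicts the continuity of $\mu$. This proves part 1.

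If $\mu$ is invariant under constants, then so is $\mu_j$, and Theorem B gives $\mu_j=D(\cdot)[\tau_j]$. Conversely, $D(f+c)=D(f)$, and invariance under constants passes to limits. This proves part 2.

For part 3 it suffices to approximate $\Gamma(\cdot)[\tau]$ uniformly on a compact set $\mathcal F\subset\mathcal C$. Choose $\chi\in C_c^\infty(\mathbb R^n)$ with $\chi(x)\tau=\tau$. Take $Y$ as in (2) for a ball containing $\operatorname{supp}\chi$. By the Weierstrass theorem, there is a form $\tau'$ with polynomial coefficients that is arbitrarily close to $\tau$ on $Y$. Then $\Gamma(\cdot)[\chi\tau']$ is close to $\Gamma(\cdot)[\tau]$ on $\mathcal F$ by (2), and it is polynomial by (3). ∎

**Remark.** If $\mu$ has compact support, the truncation can be omitted. This applies to $\mu\in\mathrm{VConv}_k$ by [K2, Corollary 6.2]. The $\mu_j$ are then averages of translates of $\mu$, so they lie in $\mathrm{VConv}_k$. This recovers the main theorem of [K1].

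## 6. Convex bodies

We use the following standard facts about normal cycles; see [AF] and [K1, §2.2].

- For every smooth $\omega$, the map $K\mapsto\mathrm{nc}(K)[\omega]$ is a continuous valuation. Constant valuations arise from multiples of the volume form of the sphere.
- The mass of $\mathrm{nc}(K)$ is bounded when $K$ stays in a fixed ball.
- An invertible affine map $g$ lifts to a diffeomorphism of $\mathbb R^d\times S^{d-1}$, depending smoothly on $g$, that carries $\mathrm{nc}(K)$ to $\pm\mathrm{nc}(gK)$. The sign is that of the determinant.
- Call $K$ *regular* if it has smooth boundary with positive Gauss curvature. Regular bodies are dense. For them, $\mathrm{nc}(K)$ is the image of the sphere under $u\mapsto(\nabla h_K(u),u)$, where $h_K$ is the support function.

The first three facts show that smooth valuations are affine-smooth. The converse, and hence Theorem C, follows from the next two propositions.

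**Proposition 6.1.** *Let $\nu$ be affine-smooth and let $R>0$. Then there is a smooth form $\omega_R$ with $\nu(K)=\mathrm{nc}(K)[\omega_R]$ for all $K\subset B_R$.*

*Proof.* Put $\nu(\emptyset)=0$ and $B=B_{R+1}\subset\mathbb R^d$. Write $g_0$ for the linear part of $g\in\mathrm{Aff}(d)$.

*Decomposition.* For a convex set $M$ and a vector $e$, the sets $M+\mathbb R_{\ge0}e$ and $M+\mathbb R_{\le0}e$ have intersection $M$ and union $M+\mathbb Re$. Apply this successively to the $d$ columns of $g_0$, intersect with $gB$, and use the valuation property. For $K\subset gB$ we obtain
$$\nu(K)=\sum_C\epsilon_C\,\nu\big((K+g_0C)\cap gB\big).$$
Here $C=C_1\times\dots\times C_d$ runs over the $3^d$ cones with $C_i\in\{\mathbb R_{\ge0},\mathbb R_{\le0},\mathbb R\}$, and $\epsilon_C=(-1)^{\#\{i:\,C_i=\mathbb R\}}$.

Let $dg$ be a left Haar measure on $\mathrm{Aff}(d)$. Choose a test function $\rho$ with integral $1$, supported so close to the identity that $gB\supset B_R$ on its support. Then $\nu(K)=\sum_C\epsilon_C\nu_C(K)$ for $K\subset B_R$, where
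$$\nu_C(K)=\int\rho(g)\,\nu\big((K+g_0C)\cap gB\big)\,dg .$$
It suffices to show that each $\nu_C$ is smooth when $\operatorname{supp}\rho$ is small enough. For $C=\mathbb R^d$, the valuation $\nu_C$ is constant. So fix $C\ne\mathbb R^d$.

*Passage to functions.* The polar cone $C^\circ$ is a nonzero face of an orthant. Choose new orthonormal coordinates in which $C^\circ\setminus\{0\}\subset\{u_d<0\}$. Let $\Omega\subset\mathrm{Aff}(d)$ be the set of all $g$ with $(g_0C)^\circ\setminus\{0\}\subset\{u_d<0\}$. This is an open neighbourhood of the identity. There are only finitely many cones, so we may assume that $\operatorname{supp}\rho\subset\Omega$ for each of them.

Put $n=d-1$. Identify $v\in\mathbb R^d$ with the affine function $v(x)=v\cdot(x,-1)$ on $\mathbb R^n$. Then $\mathbb R^d=\mathcal A$, and the action of $H$ on $\mathcal A$ makes $H$ a subgroup of $\mathrm{Aff}(d)$. A body $K$ defines the convex function
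$$f_K=\max_{v\in K}v=h_K(\cdot,-1).$$

For $g\in\Omega$, the set $S_g=\{x:(x,-1)\in(g_0C)^\circ\}$ is nonempty, compact and convex, and it depends continuously on $g$. The support function of the closed convex set $K+g_0C$ equals $h_K$ on $(g_0C)^\circ$ and $+\infty$ elsewhere. Hence
$$g_0C=\{v:v\le0\text{ on }S_g\},\qquad K+g_0C=\{v:v\le f_K\text{ on }S_g\}.$$
For $f\in\mathcal C$ define
$$W_g(f)=\{v\in gB:\ v\le f\text{ on }S_g\},\qquad\mu(f)=\int\rho(g)\,\nu(W_g(f))\,dg .$$
Then $\nu_C(K)=\mu(f_K)$. We check that $\mu$ satisfies the hypotheses of Theorem B.

*Continuity.* The convex function $\Phi_{g,f}(v)=\max_{S_g}(gv-f)$ on $B$ depends continuously on $(g,f)$ in the uniform norm, and $W_g(f)=g\{\Phi_{g,f}\le0\}$. If $\min_B\Phi_{g,f}>0$, then $W$ is empty near $(g,f)$. If $\min_B\Phi_{g,f}<0$, then $\{\Phi_{g,f}<0\}$ is dense in $\{\Phi_{g,f}\le0\}$ by convexity, so $W$ is Hausdorff continuous at $(g,f)$.

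Composing $g$ with the translation by the constant function $t$ leaves $S_g$ unchanged and adds $t$ to $\Phi_{g,f}$. By Fubini's theorem, for each $f$ the closed set of $g$ with $\min_B\Phi_{g,f}=0$ is therefore null. The sets $W_g(f)$ with $g\in\operatorname{supp}\rho$ lie in a fixed ball, so $\nu(W_g(f))$ is bounded. Thus $\mu$ is well defined, and it is continuous by dominated convergence.

*Valuation property and support.* Suppose that $f\wedge f'$ is convex. Clearly $W_g(f\wedge f')=W_g(f)\cap W_g(f')$. Lemma 2.1, applied to $f-v$ and $f'-v$ on $S_g$, gives $W_g(f\vee f')=W_g(f)\cup W_g(f')$. So $\mu$ is a valuation. It is supported in the compact set $\bigcup_{g\in\operatorname{supp}\rho}S_g$.

*$H$-smoothness.* For $p=(a,\ell)\in H$ we have $p\Omega=\Omega$ and $S_{pg}=S_g-a$. Hence $W_{pg}(p\cdot f)=p\,W_g(f)$. By the left invariance of $dg$,
$$\mu(p\cdot f)=\int_\Omega\rho(pg)\,\nu\big(p\,W_g(f)\big)\,dg .$$
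Since $\nu$ is affine-smooth, we may differentiate in $p$ under the integral any number of times. The dominated convergence argument above shows that all derivatives are jointly continuous in $(p,f)$.

*Return to bodies.* By Theorem B, $\mu=\Gamma(\cdot)[\tau]$ for some $\tau$. On the part of $\mathbb R^d\times S^{d-1}$ where $u_d<0$, define
$$Q(v,u)=(x,v(x),\nabla v)\in J^1,\qquad x=-(u_1,\dots,u_n)/u_d .$$
Since $\tau$ vanishes for large $|x|$, the form $Q^*\tau$ extends by zero to a smooth form on $\mathbb R^d\times S^{d-1}$.

Let $K$ be regular, and let $(v,u)\in\mathrm{nc}(K)$ with $u_d<0$. Then $v$ is the affine function tangent to $f_K$ at $x$, so $Q(v,u)=j^1f_K(x)$. The map $u\mapsto x$ is a diffeomorphism from the open lower hemisphere onto $\mathbb R^n$. Thus
$$\nu_C(K)=\Gamma(f_K)[\tau]=\pm\,\mathrm{nc}(K)[Q^*\tau],$$
with a sign independent of $K$. By continuity, this holds for all $K$. ∎

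**Proposition 6.2.** *Suppose that for each $R\in\mathbb N$ there is a smooth form $\omega_R$ with $\nu(K)=\mathrm{nc}(K)[\omega_R]$ for all $K\subset B_R$. Then $\nu$ is smooth.*

*Proof.* We use the first variation, as in [BB]. The contact form $\alpha=u\cdot dv$ vanishes on normal cycles. By Rumin's lemma [Ru] (see also [K1, §2.2]), there are smooth forms $\beta_R$ and $\eta_R$ with
$$d(\omega_R+\alpha\wedge\beta_R)=\alpha\wedge\eta_R .$$
Let $K\subset\operatorname{int}B_R$ be regular, and let $\psi\in C^\infty(S^{d-1})$ be extended $1$-homogeneously. For small $t$, let $K_t$ be the body with support function $h_K+t\psi$. Its normal cycle moves with velocity $X=(\nabla\psi(u),0)$, and $\alpha(X)=\psi$. Cartan's formula and Stokes' theorem give
$$\tfrac{d}{dt}\big|_0\,\nu(K_t)=\mathrm{nc}(K)[\psi\,\eta_R].\tag{11}$$
So for such $K$, the restriction of $\eta_R$ to $\mathrm{nc}(K)$ is determined by $\nu$.

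Now let $K$ be any regular body, let $(v,u)\in\mathrm{nc}(K)$, and let $R,R'>|v|$. There are arbitrarily small ellipsoids with the same outer normal and the same second fundamental form as $K$ at $v$. Their normal cycles have the same tangent space at $(v,u)$ as $\mathrm{nc}(K)$. Hence $\eta_R$ and $\eta_{R'}$ agree on this tangent space.

Take a locally finite smooth partition of unity $(\chi_R)$ on $\mathbb R^d$ with $\operatorname{supp}\chi_R\subset\operatorname{int}B_R$, and put $\eta=\sum_R\chi_R(v)\eta_R$. Then (11) holds for every regular $K$, with $\eta$ in place of $\eta_R$. Apply it to the bodies $tK$ with $\psi=h_K$, and integrate over $0<t\le1$. With $m_t(v,u)=(tv,u)$ we obtain
$$\nu(K)=\nu(\{0\})+\mathrm{nc}(K)\Big[(v\cdot u)\int_0^1m_t^*\eta\,dt\Big].$$
By continuity, this holds for all $K$. This proves the proposition, and with it Theorem C. ∎

**Proof of Corollary D.** Let $\nu$ be a continuous valuation on $\mathcal K^d$. Let $(\rho_j)$ be a smooth, compactly supported approximate identity on $\mathrm{Aff}(d)$ for a right Haar measure $d_rg$. The valuations
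$$\nu_j(K)=\int\rho_j(g)\,\nu(gK)\,d_rg$$
are affine-smooth and converge to $\nu$ uniformly on compact sets. By Theorem C, $\nu_j=\mathrm{nc}(\cdot)[\omega_j]$ for smooth forms $\omega_j$.

Extend $\omega_j$ to a smooth form on $\mathbb R^d\times\mathbb R^d$, and approximate its coefficients by polynomials uniformly on $B_j\times S^{d-1}$. By the mass bound, we obtain forms $\omega_j'$ with polynomial coefficients such that
$$|\mathrm{nc}(K)[\omega_j']-\nu_j(K)|\le1/j\qquad\text{for all }K\subset B_j .$$
The valuations $\mathrm{nc}(\cdot)[\omega_j']$ are smooth and polynomial, and they converge to $\nu$.

If $\nu$ is invariant under a closed subgroup $G\subset O(d)$, average these valuations over $G$. This replaces $\omega_j'$ by $\int_G\det(g)\,g^*\omega_j'\,dg$, which still has polynomial coefficients. Averaging does not increase the uniform error on the bodies contained in any $B_R$. ∎
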